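# Benign Overfitting of Gradient Flow beyond the Kernel Regime, with More Samples than Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-layer network trained by gradient flow can interpolate noisy labels and reach the Bayes risk when the sample size $N$ is much larger than the dimension $d$ and no kernel method is consistent. The network has the standard $m^{-1/2}$ parameterization and width $m$ slightly below $(N/d)^2$. Training uses no regularization or early stopping. As applications: 1. Quadratic single-index models with a non-zero linear part are learned by an exact interpolant for $N=d^\kappa$ and every $1<\kappa<2$. 2. The same holds for phase retrieval and the XOR-type target $x_1x_2$ when $3/2<\kappa<2$. 3. In both cases every kernel method, including the infinite-width limit of the same network, has excess risk bounded below.

The proof rests on three tools: 1. A Dvoretzky–Milman theorem for the non-affine part of the tangent features. 2. An explicit approximate trajectory, along which the signal is learned nonlinearly and the noise is absorbed linearly. 3. A leave-one-out estimate that remains valid through the escape from a saddle.

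## 1 Introduction

We study least-squares regression with a two-layer network. Given an activation $\sigma$, fixed output weights $a_1,\dots,a_m$, and $N$ independent copies $(X_i,Y_i)$ of $(X,Y)\in\mathbb R^d\times\mathbb R$, consider

$$
f_W(x)=\frac1{\sqrt m}\sum_{j=1}^m a_j\sigma(\langle W_j,x\rangle),\qquad \dot W=-\nabla_W\,\frac1{2N}\sum_{i=1}^N\big(Y_i-f_W(X_i)\big)^2. \tag{1}
$$

Our estimator $\hat f$ is the limit of $f_{W(t)}$ as $t\to\infty$. It *overfits benignly* if $\hat f(X_i)=Y_i$ for all $i$, while its excess risk $\|\hat f-f^*\|_{L_2}^2$ tends to zero at a constant noise level. Here $f^*(x)=\mathbb E[Y|X=x]$.

**The role of the sample size.** Proofs of benign overfitting for trained networks have mostly followed one of two routes. One takes $d\gtrsim N$, so that each label can be stored in its own input direction. The other takes a network that behaves like its linearization, which makes it a kernel method. Neither covers $N\gg d$ with a network that is more accurate than any kernel.

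**Learning features and fitting noise.** These two tasks place opposite demands on the dynamics. Beating a kernel requires the tangent features to change. The usual proof of interpolation requires them to change by less than their smallest singular value. We exhibit a range of widths in which both tasks succeed.

### 1.1 Our contributions

1. **We prove that gradient flow overfits benignly for $N=d^\kappa$, for every $1<\kappa<2$, on targets that no kernel method learns from $N$ samples** (Theorem 1 and Proposition 3).
2. The algorithm is (1), run to convergence from a data-independent initialization. Only the width is tuned.
3. The interpolation is exact, the noise may be heteroscedastic, and the excess risk decays polynomially in $d$.
4. We describe the whole trajectory. The affine part of the target, its quadratic part and the noise are fitted on three separate time scales.

### 1.2 Literature review

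**Linear and kernel methods.** Benign overfitting in linear regression is explained by splitting the features into a part that estimates the signal and a part that absorbs the noise [1, 2]. Lecué and Shang [3] and Gavrilopoulos, Lecué and Shang [4] control the second part by a Dvoretzky–Milman theorem, and we use this technique for tangent features. Kernel methods and linearized networks with $N\gg d$ are treated in [5, 6], and networks in the kernel regime in [7, 8].

**Nearly orthogonal data.** Beyond the kernel regime, benign overfitting has been proved for several classification models [9, 10, 11, 12, 13]. These results require $d\gtrsim N$, and often $d\gtrsim N^2$.

**Beating kernels.** Networks can learn low-rank polynomials from fewer samples than kernels. This was shown with modified or regularized training in [14, 15, 16], and with projected gradient flow in [17]. These works do not analyze the interpolation of label noise. Vardhan, Taheri and Mazumdar [18] study flattest interpolants of multi-index models when the signal-to-noise ratio grows.

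**Further questions.** Frei, Chatterji and Bartlett [9, Section 5] ask: **when can benign overfitting occur in a network with more parameters than samples, but more samples than input dimensions?** They also ask about nonlinear optimal predictors. Montanari and Urbani [19, Question Q3] ask: **can feature learning be reconciled with the regime in which the network overfits?** Using dynamical mean-field theory, they predict that in their model the features are unlearned when interpolation sets in. Theorem 1 gives a positive answer to both questions in least-squares regression.

### 1.3 Structure of the paper

Section 2 introduces the model and the tools. Section 3 states the main results, and Section 4 gives applications. Section 5 lists open directions. All proofs are in Section 6.

### 1.4 Notations

We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix. Let $\operatorname{av}_j=m^{-1}\sum_{j\le m}$. For a family $p=(p_j)_{j\le m}$ of numbers or vectors, set $\|p\|^2=\operatorname{av}_j|p_j|^2$. Products of families are taken neuron by neuron. The parameter space is $\Theta=(\mathbb R^d)^m$ with this norm.

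On $\mathbb R^N$ we use $\|c\|_N^2=N^{-1}\sum_ic_i^2$, and we identify a function with its values on the sample. Adjoints and operator norms refer to these two Hilbert structures. The letter $\mathsf g$ denotes a standard Gaussian variable, and $\varphi^\circ=\varphi-\mathbb E\varphi(\mathsf g)$.

The constants $c,C$, and those in $\lesssim$ and $\asymp$, depend only on the fixed parameters of Assumptions 1–3. We fix an arbitrarily small $\varepsilon>0$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le d^{C\varepsilon}B$ for large $d$, with $C$ independent of $\varepsilon$. "With high probability" means with probability tending to $1$ as $d\to\infty$.

## 2 Tools

### 2.1 Statistical model and tangent features

**Assumption 1 (data).** $X\sim\mathcal N(0,I_d)$ and $Y=f^*(X)+\xi$, where $\mathbb E[\xi|X]=0$ and $\mathbb E[\exp(\xi^2/M^2)|X]\le2$. Moreover,

$$
f^*(x)=b_0+\langle b,x\rangle+\lambda\chi(x),\qquad \chi(x)=\langle z,Dz\rangle-\operatorname{Tr}D,\qquad z=U^\top x .
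$$

Here $U\in\mathbb R^{d\times K}$ has orthonormal columns, $D$ is diagonal with entries $\pm1$, and $|b_0|+|b|\le M$. The numbers $K$, $M$ and $\lambda>0$ are fixed.

**Assumption 2 (network).** The activation $\sigma$ is $C^3$, and its first three derivatives are bounded. The numbers $c_1=\mathbb E\sigma'(\mathsf g)$ and $c_2=\mathbb E\sigma''(\mathsf g)$ are non-zero.

The width $m$ is even. For $j\le m/2$, the variables $a_j\sim\mathrm{Unif}[-1,1]$ and $w_j=W_j(0)\sim\mathrm{Unif}(S^{d-1})$ are independent of each other and of the data. The mirror neuron $j'=j+m/2$ has $(a_{j'},w_{j'})=(-a_j,w_j)$.

Softplus, GELU and SiLU satisfy this assumption. Mirroring is the usual way to make the initial output zero [20]. Replacing $(\sigma,a)$ by $(-\sigma,-a)$ if necessary, we assume $c_2>0$.

**Assumption 3 (scaling).** $N=\lfloor d^\kappa\rfloor$ and $m\asymp(N/d)^2d^{-2\gamma}$, where $0<10\gamma<\min(\kappa-1,2-\kappa)$. In addition, one of the following holds:

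- **(A)** $K=1$ and $|U^\top b|\ge1/M$;
- **(B)** $10\gamma<2\kappa-3$.

**Key quantities.** Let $\bar a=\operatorname{av}_ja_j^2$, which lies in $[1/4,1]$ with high probability. Set

$$
\alpha=\sqrt m,\qquad \nu=\frac Nd,\qquad \eta=\frac1{\sqrt m}+\frac1{\sqrt d},\qquad \delta=\eta\sqrt\nu,\qquad T=\frac{\nu}{\alpha\,\bar a\operatorname{Var}\sigma'(\mathsf g)} .
$$

Assumption 3 gives the following relations, which we use throughout:

$$
T\asymp \frac\nu\alpha\asymp d^\gamma,\qquad T\nu^{-1/2}\lesssim\delta\lesssim T^{-4},\qquad \alpha\eta\ge1,\qquad \alpha\eta^2\asymp\frac{\delta^2}T. \tag{2}
$$

**The flow.** Write $W=w+\theta$, $f_\theta=f_W$ and $r=Y-f_\theta\in\mathbb R^N$. The differential of $\theta\mapsto f_\theta$ is $\alpha J_\theta$, where

$$
(J_\theta\theta')(x)=\operatorname{av}_j a_j\sigma'(\langle w_j+\theta_j,x\rangle)\langle\theta'_j,x\rangle .
$$

For $c\in\mathbb R^N$, let $H_c(v)=N^{-1}\sum_ic_i\sigma(\langle v,X_i\rangle)$, so that $(J_\theta^*c)_j=a_j\nabla H_c(w_j+\theta_j)$. After speeding up time by the factor $\alpha$, the flow (1) becomes

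$$
\dot\theta=J_\theta^*r,\qquad \theta(0)=0,\qquad \tfrac{d}{dt}\|r\|_N^2=-2\alpha\|J_\theta^*r\|^2. \tag{3}
$$

Its speed is bounded, so it exists for all times.

**Decomposition of the tangent features.** We split $J=J_0$ as $J_1+J_2$, where

$$
(J_1\theta)(x)=c_1\langle\operatorname{av}_ja_j\theta_j,x\rangle+c_2\operatorname{av}_ja_j\langle\theta_j,w_j\rangle
$$

is an affine function. The range of $J_1^*$ lies in

$$
\Theta_1=\{a(v+sw):v\in\mathbb R^d,\ s\in\mathbb R\}.
$$

We define $\tilde J=\tilde J_1+\tilde J_2$ in the same way, with $\sigma$ replaced by $\sigma'$, also in the definitions of $c_1$ and $c_2$.

### 2.2 A Dvoretzky–Milman theorem for tangent features

The next result says that $J_2^*$ is almost a multiple of an isometry, while the functions $J_2\theta$ are much smaller in $L_2$ than $J_2$ is on the sample.

**Proposition 1.** *With high probability, $\|J_2\theta\|_{L_2}+\|\tilde J_2\theta\|_{L_2}\lesssim\eta\|\theta\|$ for all $\theta\in\Theta$, and*

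$$
\|\alpha T\,J_2J_2^*-I\|\prec\delta,\qquad \|J_2\|+\|\tilde J_2\|\lesssim\nu^{-1/2}.
$$

### 2.3 Perturbation of the tangent features

Let $|\theta|_X^2=\max_{i\le N}\operatorname{av}_j\langle\theta_j,X_i\rangle^2$.

**Proposition 2.** *With high probability, for all $c\in\mathbb R^N$, $v\in\mathbb R^d$ and $\theta,\theta'\in\Theta$,*

$$
|\nabla^2H_c(v)|\prec\|c\|_N+\nu^{-1}\|c\|_\infty, \tag{4}
$$

$$
\|J_\theta-J_{\theta'}\|\prec\|\theta-\theta'\|+\nu^{-1/2}\min(1,|\theta-\theta'|_X). \tag{5}
$$

The last terms in (4) and (5) measure the effect of a single sample point. We will control them by a leave-one-out argument.

## 3 Main Results

### 3.1 Our results

**Theorem 1.** *Suppose Assumptions 1–3 hold, and let $\gamma'<\gamma$. With high probability the flow (1) converges, and its limit satisfies:*

1. *$\hat f(X_i)=Y_i$ for every $i\le N$;*
2. *$\|\hat f-f^*\|_{L_2}^2\le d^{-\gamma'}$;*
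3. *$\operatorname{av}_j|U^\top W_j(\infty)|^2\gtrsim m^{-1/2}$.*

At initialization, the quantity in item 3 is of order $1/d$. Training therefore multiplies it by at least $c\,d^{2-\kappa+\gamma}$.

The following standard dimension count shows that no linearization can explain Theorem 1.

**Proposition 3.** *Let $U$ be uniformly distributed, and let $V\subset L_2$ be a random subspace of dimension at most $N$, independent of $U$. If $N\ge d$, then*

$$
\mathbb E\inf_{f\in V}\|f-f^*\|_{L_2}^2\ge2\lambda^2K\big(1-3KN/d^2\big).
$$

This applies to the span of the kernel sections at $X_1,\dots,X_N$, for any kernel chosen independently of $U$. It covers every regularization parameter, the network linearized at initialization, and the infinite-width limit.

**The three time scales.** In the time units of (3), the affine part of $f^*$ is fitted at times of order $1/\alpha$. The components $U^\top W_j$ then grow exponentially and fit $\lambda\chi$ within time $O(\log d)$. The noise is absorbed through $J_2$ at times of order $T=d^{\gamma+o(1)}$.

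In case (A), the affine fit itself starts the exponential growth, by moving $U^\top W_j$ by about $a_j/\alpha$. This mechanism needs the $|a_j|$ to be unequal. When $m\ll d$, this displacement exceeds the random initial alignment $d^{-1/2}$, which is why $\kappa$ can be arbitrarily close to $1$.

### 3.2 Comparison with previous results

- In [9, 10, 11, 12, 13] the ratio $N/d$ is bounded or tends to zero. Here it grows polynomially. Those papers treat classification, whereas we treat regression.
- The predictors in [5, 6] are kernel predictors, so Proposition 3 applies to them. The networks in [7, 8] are analyzed through kernel approximations.
- The separations in [14, 15, 16, 17] do not describe what happens once the noise is interpolated. To our knowledge, Theorem 1 is the first result with $N\gg d$ in which a network trained by unmodified gradient flow interpolates constant-level noise, is consistent, and beats all kernel methods.
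- The unlearning predicted in [19] concerns $N\asymp d$ and equal initial output weights, so it does not conflict with Theorem 1. Our result shows that interpolation need not undo feature learning.

## 4 Applications

### 4.1 Single-index models with almost linear sample size

**Corollary 1.** *Let $f^*(x)=g(\langle u,x\rangle)$, where $|u|=1$ and $g$ is a fixed polynomial of degree two with $g'(0)\ne0$. For every $1<\kappa<2$ and all small $\gamma>0$, gradient flow with $N=\lfloor d^\kappa\rfloor$ and $m\asymp d^{2\kappa-2-2\gamma}$ overfits benignly.*

This is case (A). Linear regression already needs $N\gtrsim d$, so the lower limit on $\kappa$ is the natural one.

### 4.2 Phase retrieval and XOR

**Corollary 2.** *Let $f^*(x)=\langle u,x\rangle^2$ or $f^*(x)=\langle u,x\rangle\langle v,x\rangle$, with $u,v$ orthonormal. The conclusion of Corollary 1 holds for every $3/2<\kappa<2$.*

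This is case (B). For the second target, take $U=(u+v,\,u-v)/\sqrt2$, $D=\operatorname{diag}(1,-1)$ and $\lambda=1/2$. In both corollaries, Proposition 3 shows that kernel methods need $N\gtrsim d^2$ to be consistent for all directions.

## 5 Further work

Our argument follows a single escape from a saddle. For this reason, the non-zero eigenvalues of the quadratic part are assumed to have the same modulus. Unequal moduli and links of higher degree lead to several successive escapes, which we do not treat. We also leave open ReLU activations, trained output weights, classification losses and widths far below $(N/d)^2$.

## 6 Proofs

We begin with some definitions.

**The reduced dynamics.** Let $v_0=b/(\alpha c_1\bar a)$. Define $\omega_j(\tau)\in\mathbb R^K$ by

$$
\omega_j(0)=U^\top(w_j+a_jv_0),\qquad \partial_\tau\omega_j=a_jD(\omega_j-\mu),\qquad \mu=\bar a^{-1}\operatorname{av}_ja_j^2\omega_j .
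$$

Let $p_j=\omega_j-\omega_j(0)$, with coordinates $p_j^l$. The choice of $\mu$ gives $\operatorname{av}_ja_jp_j=0$. Put

$$
Q=\tfrac12\alpha c_2\operatorname{av}_ja_j\omega_j\omega_j^\top,\qquad q=\operatorname{Tr}(DQ)/K .
$$

These quantities are evaluated at $\tau=\tau(t)$, defined by

$$
\tau(0)=0,\qquad \dot\tau=2c_2E_\chi,\qquad E_\chi=\lambda-q(\tau)-\frac{\tau}{2c_2T}.
$$

Set $E_\xi=e^{-t/T}$, and $A_\psi=\int_0^tE_\psi$ for $\psi\in\{\xi,\chi\}$. Then

$$
E_\xi=1-A_\xi/T,\qquad E_\chi=\lambda-q-A_\chi/T. \tag{6}
$$

With $\bar t=1+\min(t,T)$, define three non-decreasing scales:

$$
R=\eta e^{\tau},\qquad S=R+\bar t\,\nu^{-1/2},\qquad Z=\frac{\bar t\,\delta}T+\alpha\eta R\,\bar t+\alpha S^3+\frac{\alpha R^2}{T^4}.
$$

Finally, let $T_*=T\log^2d$.

**Lemma 1.** *With high probability, for all $t\ge0$:*

1. *$\|\omega\|+\|\partial_\tau\omega\|\lesssim R$ and $\max_j|\omega_j|\prec R$.*
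2. *$0<E_\chi\lesssim e^{-t/T}$, $\tau\lesssim\log d$ and $R\prec\alpha^{-1/2}$. If $t\ge\log^2d$, then $R\gtrsim\alpha^{-1/2}$.*
3. *$|Q-qD|\prec\alpha R^2T^{-4}$.*

The proof is in Section 6.2.3. By (2) and Lemma 1,

$$
\nu^{-1/2}\le S\lesssim Z\prec T^{-3},\qquad S\prec T\nu^{-1/2}\lesssim\delta. \tag{7}
$$

**The reference curve.** For $\psi\in\{\xi,\chi\}$, let $G^\psi=J_2^*\psi-\mathbb EJ_2^*\psi$, where the expectation is over the data. Gaussian integration by parts gives

$$
\mathbb EJ_2^*\xi=0,\qquad (\mathbb EJ_2^*\chi)_j=a_j\big(2c_2UDU^\top w_j+O(|U^\top w_j|^2)\big). \tag{8}
$$

With $s=(b_0-\operatorname{Tr}Q)/(\alpha c_2\bar a)$, define

$$
\Lambda=a(v_0+sw)+\sum_\psi A_\psi G^\psi,\qquad \hat\theta=Up+\Lambda,\qquad \hat r=E_\xi\,\xi+E_\chi\,\chi .
$$

The family $\Lambda$ is *odd*, meaning that $\Lambda_{j'}=-\Lambda_j$.

### 6.1 Proof of Theorem 1

#### 6.1.1 Stochastic argument

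Let $\theta^{(i)}$ be the solution of (3) with the $i$-th term of the gradient deleted, keeping the factor $1/N$. For $\pi\in\mathbb R^m$, let $\Phi^\varphi_\pi(x)=\operatorname{av}_j\pi_j\varphi^\circ(\langle w_j,x\rangle)$.

Let $\Omega_0$ be the event on which the conclusions of Propositions 1 and 2 and of Lemma 1 hold, together with the following properties.

**(E1)** $\bar a\ge1/4$, $\max_j|U^\top w_j|\prec d^{-1/2}$, and $|\operatorname{av}_j\pi_jw_j|\lesssim\eta\|\pi\|$ for all $\pi\in\mathbb R^m$.

**(E2)** For all $i,j$, we have $|X_i|\le2\sqrt d$ and $|U^\top X_i|+|\xi_i|+|\langle b,X_i\rangle|+|\langle w_j,X_i\rangle|\prec1$. Also $\|\ell\|_N\asymp\|\ell\|_{L_2}$ for all affine $\ell$.

**(E3)** For $\psi\in\{\xi,\chi\}$ and all $i,j$,

$$
\|J_1^*\psi\|+|G_j^\psi|+|\langle G^\psi_j,X_i\rangle|\prec\nu^{-1/2},\qquad |U^\top G_j^\psi|\prec N^{-1/2},\qquad \|J_1G^\psi\|_{L_2}\prec\eta\nu^{-1/2}.
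$$

**(E4)** For $1/2\le|v|\le2$, we have $|\nabla^2H_\xi(v)|\prec\nu^{-1/2}$ and

$$
|\nabla^2H_\chi(v)-2c_2UDU^\top|\le C\big(|U^\top v|+\big||v|-1\big|\big)+O_\prec(\nu^{-1/2}).
$$

**(E5)** For all $t$, for $\varphi\in\{\sigma',\sigma''\}$, and for every product $\pi$ of $n\in\{0,1,2\}$ of the families $p^l$,

$$
\max_i|\Phi^\varphi_{a\pi}(X_i)|+\max_i|\Phi^\varphi_{a^2\pi}(X_i)|+\|J_2(a\pi w)\|_N\prec\eta R^n .
$$

**(E6)** For all $i$ and all $t\le T_*$, $\big(\operatorname{av}_j\langle\theta_j^{(i)},X_i\rangle^2\big)^{1/2}\prec\|\theta^{(i)}\|+1/d$.

**Lemma 2.** *$\mathbb P(\Omega_0)\to1$.*

The proof is in Section 6.2.4. We record four consequences of these properties.

If $\varphi$ is Lipschitz, (E1) shows that the centered function $\Phi^\varphi_\pi$ is $O(\eta\|\pi\|)$-Lipschitz. Gaussian concentration then gives

$$
\|\Phi_\pi^\varphi(X)\|_{\psi_2}\lesssim\eta\|\pi\|. \tag{9}
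$$

Next, $\|J_2\theta\|_{L_4}+\|\tilde J_2\theta\|_{L_4}\lesssim\|\theta\|$. Truncating $\psi\in\{\xi,\chi,z_l\}$ at level $\log^2d$ and using Proposition 1 yields

$$
\|\psi\,J_2\theta\|_{L_2}+\|\psi\,\tilde J_2\theta\|_{L_2}\prec\eta\|\theta\|. \tag{10}
$$

Since $J_2(a\pi v)=\langle v,\cdot\rangle\Phi^{\sigma'}_{a^2\pi}$, the families in (E5) satisfy

$$
\|J_2(a\pi(v+s'w))\|_N\prec\eta R^n(|v|+|s'|)\quad\text{for all }v,s'. \tag{11}
$$

Finally, for $\theta=a(v+s'w)\in\Theta_1$, (E1) and (E2) give

$$
J_1\theta=\bar a\,(c_1\langle v,\cdot\rangle+c_2s')+O(\eta\|\theta\|),\qquad \|J_1\theta\|_N\asymp\|\theta\|\asymp|v|+|s'|. \tag{12}
$$

The rest of Section 6.1 takes place on $\Omega_0$ and is deterministic.

#### 6.1.2 Properties of the reference curve

**Lemma 3.** *For all $t\ge0$:*

1. *$|\hat\theta_j|+|\langle\hat\theta_j,X_i\rangle|\prec S$ and $U^\top(w_j+\hat\theta_j)=\omega_j+O_\prec(S^2)$, for all $i,j$.*
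2. *The vector $\zeta=Y-f_{\hat\theta}-\hat r$ satisfies $\|\zeta\|_N\prec Z$. Moreover, $\|f_{\hat\theta}-f^*\|_{L_2}\prec|\lambda-q|+T^{-3}$.*
3. *$\frac d{dt}\hat\theta=J_{\hat\theta}^*\hat r+\mathfrak s+\mathfrak b$, where $\mathfrak s\in\Theta_1$, $\|\mathfrak s\|\prec Z$ and $\|\mathfrak b\|\prec S^2$.*
4. *$\|J_{\hat\theta}^*c\|\gtrsim\nu^{-1/2}\|c\|_N$ for all $c\in\mathbb R^N$.*

**Proof.** *Item 1.* We have $|v_0|+|s|\prec1/\alpha\le\eta$ and $A_\psi\lesssim\bar t$. The first bound follows from Lemma 1, (E2) and (E3). The error in the second is

$$
a_jsU^\top w_j+\sum_\psi A_\psi U^\top G_j^\psi=O_\prec(\eta^2+\bar tN^{-1/2})=O_\prec(S^2).
$$

*Item 2.* The errors below hold in both $\|\cdot\|_N$ and $L_2$. In the second-order Taylor expansion of $f_{\hat\theta}$, the term quadratic in $\Lambda$ cancels between mirror neurons. Hence

$$
f_{\hat\theta}=\alpha J\hat\theta+\frac\alpha2\operatorname{av}_ja_j\sigma''(\langle w_j,\cdot\rangle)\langle p_j,z\rangle^2+\alpha\sum_lz_l\,\tilde J(p^l\Lambda)+O_\prec(\alpha S^3).
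$$

We estimate the terms in turn.

- Since $\operatorname{av}_ja_jp_j=0$, we have $\alpha J(Up)=\alpha\sum_lz_l\Phi^{\sigma'}_{ap^l}$. This is $O_\prec(\alpha\eta R)$ by (E5) and (9).
- By (11), (12) and Proposition 1, $\alpha J(a(v_0+sw))=\langle b,\cdot\rangle+b_0-\operatorname{Tr}Q+O_\prec(\eta)$.
- By (E3), $\alpha A_\psi J_1G^\psi=O_\prec(\alpha\bar t\eta\nu^{-1/2})=O_\prec(\bar t\delta/T)$.
- In the second term, replacing $\sigma''$ by $c_2$ costs $O_\prec(\alpha\eta R^2)$, by (E5) and (9). Replacing $p$ by $\omega$ costs $O_\prec(\alpha\eta R)$, because $\|\omega(0)\|\lesssim\eta$. What remains is $\langle z,Qz\rangle=\operatorname{Tr}Q+q\chi+O_\prec(\alpha R^2T^{-4})$.
- We have $\|p^l\Lambda\|\prec R\bar t\nu^{-1/2}$. Proposition 1 and (10) give $z_l\tilde J_2(p^l\Lambda)=O_\prec(R\bar t/\nu)=O_\prec(\eta R\bar t)$.
- The coefficients of $\tilde J_1(p^l\Lambda)$ are bounded multiples of $\langle\Lambda,ap^l(v+s'w)\rangle$, with $|v|+|s'|\le1$. The parts $A_\psi J_2^*\psi$ of $\Lambda$ contribute $O_\prec(\eta R\bar t)$, by (11). The remaining parts have norm $O_\prec(\eta\bar t)$ by (8), so they obey the same bound.

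Altogether,

$$
f_{\hat\theta}=b_0+\langle b,\cdot\rangle+q\chi+\alpha\sum_\psi A_\psi J_2G^\psi+O_\prec(Z).
$$

In $L_2$, the sum over $\psi$ is $O_\prec(\alpha T\eta\nu^{-1/2})=O_\prec(\delta)$. This proves the second assertion.

On the sample, Proposition 1 and (8) give

$$
\alpha J_2G^\psi=\psi/T+O_\prec\big(\delta/T+\alpha(\nu d)^{-1/2}\big)=\psi/T+O_\prec(\delta/T).
$$

The first assertion now follows from (6).

*Item 3.* By definition,

$$
\tfrac d{dt}\hat\theta_j=2c_2E_\chi a_jUD\omega_j+\sum_\psi E_\psi G_j^\psi+a_j\big(\dot sw_j-2c_2E_\chi UD\mu\big).
$$

On the other hand, integrate (E4) along the segment from $w_j$ to $w_j+\hat\theta_j$ and use (8). This gives

$$
(J_{\hat\theta}^*\hat r)_j=(J_1^*\hat r)_j+\sum_\psi E_\psi G_j^\psi+2c_2E_\chi a_jUDU^\top(w_j+\hat\theta_j)+O_\prec(S^2).
$$

By item 1, the claim holds with $\mathfrak s=a(\dot sw-2c_2E_\chi UD\mu)-J_1^*\hat r$. Indeed $|\dot s|\lesssim R^2$, $|\mu|\lesssim R$ and $\|J_1^*\hat r\|\prec\nu^{-1/2}$.

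*Item 4.* Let $\|c\|_N=1$ and $\bar p_j=(p_j+p_{j'})/2$. Project $J^*_{\hat\theta}c$ orthogonally onto the odd families. In the first-order expansion of $\sigma'$, the contribution of $\Lambda$ cancels between mirror neurons. The projection therefore equals

$$
J^*c+\sum_l\bar p^{\,l}\,\tilde J^*(z_lc)+O_\prec(S^2)=J_2^*c+V+O_\prec(R\nu^{-1/2}+S^2),
$$

where $V=J_1^*c+\sum_l\bar p^{\,l}\tilde J_1^*(z_lc)$. The error term is $o(\nu^{-1/2})$.

We have $\|V-J_1^*c\|\prec R$. Since $J_2^*c$ is odd, we may replace $\bar p$ by $p$ in $\langle J_2^*c,V\rangle$. Then (11) gives

$$
|\langle J_2^*c,V\rangle|\prec\eta\big(\|J_1^*c\|+R\big)\prec\eta\big(\|V\|+R\big).
$$

It follows that $\|J_2^*c+V\|^2\ge\|J_2^*c\|^2-O_\prec(\eta R)$. By Proposition 1, $\|J_2^*c\|^2\gtrsim1/\nu$, whereas $\eta R\prec\delta\sqrt T/\nu$. ∎

#### 6.1.3 The flow follows the reference curve

**An affine correction.** Define $k(t)\in\Theta_1$ by

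$$
\dot k=J_1^*\ell-\mathfrak s,\qquad \ell=\zeta-\alpha J_1k,\qquad k(0)=-\hat\theta(0).
$$

By (12), $J_1^*J_1\succeq cI$ on $\Theta_1$. Also $\|k(0)\|\prec1/\alpha$, and $Z$ is non-decreasing. Duhamel's formula gives

$$
\alpha\|k\|+\|\ell\|_N\prec\tilde Z:=Z+e^{-c\alpha t}. \tag{13}
$$

We will need three integral bounds:

$$
\int_0^{T_*}\frac{\tilde Z}R\,dt\prec\sqrt{\frac\alpha T},\qquad \int_0^{T_*}\frac{S\tilde Z}R\,dt\prec\frac1T,\qquad \int_0^{T_*}\frac SR\,dt\prec\frac1\delta. \tag{14}
$$

For $t\le\log^2d$, we have $R\ge\eta$, $S\prec R+\nu^{-1/2}$ and $Z\prec\delta/T+\alpha\eta R+\alpha R^2T^{-4}$. Hence $Z/R\prec\sqrt{\alpha/T}$, $SZ/R\prec1/T$ and $S/R\prec1/\delta$.

For $t\ge\log^2d$, we have $R\gtrsim\alpha^{-1/2}$, $S/R\prec\sqrt T$ and $Z\prec T^{-3}$. These times contribute $O_\prec(\sqrt\alpha\,T^{-2})$, $O_\prec(T^{-3/2})$ and $O_\prec(T^{3/2})$ to the three integrals. The exponential in $\tilde Z$ contributes $O(1)$ to the first and $O_\prec(\delta)$ to the second. This proves (14).

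**The bootstrap.** Put $h=\theta-\hat\theta-k$ and $\Delta^{(i)}=\theta-\theta^{(i)}$. Consider the conditions

$$
\|h\|\le\alpha^{-1/2}T^{-3/4},\qquad \max_j|\theta_j|\le T^{-1/4},\qquad \max_i\,(\alpha+\sqrt d)\|\Delta^{(i)}\|\le T^{-1}. \tag{15}
$$

The three left-hand sides vanish at $t=0$. Assume that (15) holds on $[0,t_1]$, with $t_1\le T_*$. We will improve each bound by a power of $T$. By continuity, (15) then holds on $[0,T_*]$.

Below, all integrals are over $[0,t_1]$, and $\varpi$ denotes various non-negative functions with $\int\varpi=o(1)$.

**Consequences of (15).** We have $\|h+k\|\lesssim\nu^{-1/2}T^{-1/4}$, so $\|\theta\|+\|\theta^{(i)}\|\prec S$. Property (E6) and the third condition in (15) give

$$
|\theta|_X\prec1/T,\qquad |Y_i-f_{\theta^{(i)}}(X_i)|\prec\alpha S. \tag{16}
$$

Let $\rho=r-\hat r$. Since $|f_\theta(X_i)|\lesssim\alpha|\theta|_X$, we get $\|\rho\|_\infty\prec\alpha/T$. By (4) and (E4), every $v$ within distance $2T^{-1/4}$ of some $w_j$ satisfies

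$$
|\nabla^2H_\rho(v)|\prec\|\rho\|_N+T^{-2},\qquad |\nabla^2H_{\hat r}(v)|\le(1+CT^{-1/4})\dot\tau+O_\prec(\nu^{-1/2})\le\dot\tau+\varpi. \tag{17}
$$

Thus perturbations are amplified at the same rate as $R$.

**Step 1: the distance to the reference.** Let $\bar J$ be the average of $J_{\theta'}$ over the segment $\theta'\in[\hat\theta,\theta]$. Then $f_\theta-f_{\hat\theta}=\alpha\bar J(h+k)$. By (5) and Proposition 1, $\|\bar J-J_1\|\prec S$. Consequently,

$$
\rho=\ell-\alpha(\bar J-J_1)k-\alpha\bar Jh,\qquad \|\rho\|_N\prec\tilde Z+\alpha\|\bar Jh\|_N. \tag{18}
$$

Lemma 3 and the equation for $k$ give the identity

$$
\dot h=(J_\theta-J_{\hat\theta})^*\hat r+(J_\theta-\bar J)^*\rho+(\bar J-J_1)^*\ell-\mathfrak b-\alpha\bar J^*(\bar J-J_1)k-\alpha\bar J^*\bar Jh .
$$

Take the inner product with $h$. Bound the first two terms by (17), and the next three by (13), (7) and Lemma 3. We obtain

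$$
\begin{aligned}
\langle h,\dot h\rangle\le{}&(\dot\tau+\varpi)\|h\|\,\|h+k\|-\alpha\|\bar Jh\|_N^2\\
&+O_\prec\Big((\tilde Z+T^{-2}+\alpha\|\bar Jh\|_N)\|h\|\,\|h+k\|+S\tilde Z\|h\|+S\tilde Z\|\bar Jh\|_N\Big).
\end{aligned}
$$

Apply Young's inequality to the two terms that are linear in $\|\bar Jh\|_N$. We have $\alpha\|h+k\|^2\lesssim T^{-3/2}$ and $\|k\|\prec S\tilde Z$, and also $\int(\tilde Z+T^{-3/2})\prec T^{-1/2}$. Therefore

$$
\tfrac d{dt}\|h\|^2+\alpha\|\bar Jh\|_N^2\le2(\dot\tau+\varpi)\|h\|^2+O_\prec\big(S\tilde Z\|h\|+S^2\tilde Z^2/\alpha\big).
$$

Divide by $R^2$ and apply Gronwall's inequality. Since $\tilde Z\prec1\le\alpha R$, the bounds (14) and (7) give

$$
\sup_{t\le t_1}\frac{\|h\|^2}{R^2}+\int\frac{\alpha\|\bar Jh\|_N^2}{R^2}\prec\Big(\int\frac{S\tilde Z}R\Big)^2+\int\frac{S^2\tilde Z^2}{\alpha R^2}\prec\frac1{T^2}. \tag{19}
$$

In particular $\|h\|\prec\alpha^{-1/2}T^{-1}$, which improves the first condition.

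Combining (18), (14) and (19) with the Cauchy–Schwarz inequality, we also get

$$
\int\frac{\|\rho\|_N}R\prec\sqrt{\frac\alpha T},\qquad\text{and hence}\qquad\int\|\rho\|_N\prec T^{-1/2}. \tag{20}
$$

**Step 2: individual neurons.** By (E3), (8) and (12), $|(J^*\hat r)_j|\prec\nu^{-1/2}\lesssim Z$. By (E2), $|\nabla H_\rho|\lesssim\|\rho\|_N$ everywhere. With (17), this gives

$$
|\dot\theta_j|\le(\dot\tau+\varpi)|\theta_j|+O_\prec(Z+\|\rho\|_N).
$$

Gronwall's inequality, (14) and (20) yield $|\theta_j|\prec R\sqrt{\alpha/T}\prec T^{-1/2}$. This improves the second condition.

**Step 3: leaving one sample out.** We use leave-one-out trajectories in the manner of [21]. Fix $i$, write $\Delta=\Delta^{(i)}$, and let $\check J$ be the average of $J_{\theta'}$ over $[\theta^{(i)},\theta]$. The residual of $\theta^{(i)}$ on the full sample is $r+\alpha\check J\Delta$. By (16), the deleted gradient term has norm $O_\prec(\alpha S\sqrt d/N)$. Hence

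$$
\dot\Delta=(J_\theta-J_{\theta^{(i)}})^*r-\alpha J_{\theta^{(i)}}^*\check J\Delta+O_\prec(\alpha S\sqrt d/N).
$$

Since $|\Delta_j|\le\alpha\|\Delta\|\le1/T$, the bounds (17) apply between $w_j+\theta_j$ and $w_j+\theta^{(i)}_j$. By (20), the first term has norm at most $(\dot\tau+\varpi)\|\Delta\|$.

For the second term, (5) and (15) give $\|\check J-J_{\theta^{(i)}}\|\prec\nu^{-1/2}/T$. Therefore

$$
-\alpha\langle J_{\theta^{(i)}}\Delta,\check J\Delta\rangle_N\le\tfrac\alpha4\|\check J-J_{\theta^{(i)}}\|^2\|\Delta\|^2\le\varpi\|\Delta\|^2 .
$$

Now use Gronwall's inequality, (14) and the identity $\alpha+\sqrt d=\alpha\eta\sqrt d$:

$$
(\alpha+\sqrt d)\|\Delta\|\prec\alpha\eta\sqrt d\cdot\alpha^{-1/2}\cdot\frac{\alpha\sqrt d}{N\delta}=\Big(\frac\alpha\nu\Big)^{3/2}\asymp T^{-3/2}.
$$

This improves the third condition and closes the bootstrap.

#### 6.1.4 Interpolation and excess risk

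**Interpolation.** On $[0,T_*]$, the bounds (5), (15), (16) and item 1 of Lemma 3 give $\|J_\theta-J_{\hat\theta}\|\prec\nu^{-1/2}T^{-1/4}$. By item 4 of Lemma 3,

$$
\|J_\theta^*c\|\gtrsim\nu^{-1/2}\|c\|_N\quad\text{for all }c\in\mathbb R^N. \tag{21}
$$

Then (3) gives $\|r(T_*)\|_N\le e^{-c\log^2d}$.

By (5), the bound (21) persists as long as $\|\theta-\theta(T_*)\|\le d^{-2}$. During that time, (3) implies

$$
\|\dot\theta\|\le-C\,\frac{\sqrt\nu}\alpha\,\frac d{dt}\|r\|_N .
$$

The path after time $T_*$ therefore has length at most $e^{-c\log^2d}$, and it never leaves this ball. So $\theta(t)$ converges and $r(t)\to0$, which proves item 1. It also suffices to prove items 2 and 3 at time $T_*$.

**Excess risk.** At time $T_*$, we have $|\lambda-q|=E_\chi+\tau/(2c_2T)\prec1/T$. Lemma 3 gives $\|f_{\hat\theta}-f^*\|_{L_2}\prec1/T$.

Let $y=h+k$, so that $\|y\|\prec\alpha^{-1/2}/T$. Write

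$$
f_\theta-f_{\hat\theta}=\alpha J_1y+\alpha(\bar J-J_1)y .
$$

The second term is $O_\prec(\alpha S\|y\|)=O_\prec(T^{-1/2})$ on the sample. The same bound holds in $L_2$, by Proposition 1 and the inequality $\|(\bar J-J)y\|_{L_2}\lesssim(\|\theta\|+\|\hat\theta\|)\|y\|$.

On the sample, the left-hand side equals $\hat r+\zeta-r=O_\prec(T^{-3})$. Hence $\|\alpha J_1y\|_N\prec T^{-1/2}$. Since $J_1y$ is affine, (E2) transfers this bound to $L_2$. Thus $\|f_\theta-f^*\|_{L_2}^2\prec1/T$. Item 2 follows by taking $\varepsilon$ small.

**Alignment.** Since $q=\lambda+o(1)$, we have $\|\omega\|^2\gtrsim1/\alpha$. By Lemma 3,

$$
\|U^\top(w+\theta)-\omega\|\prec S^2+\|y\|\prec\alpha^{-1/2}/T .
$$

This proves item 3. ∎

### 6.2 Auxiliary proofs

Properties (E1) and (E2) are standard bounds for sub-Gaussian vectors and matrices [22]. Except in Section 6.2.3, we condition on an initialization satisfying (E1), so that (9) holds.

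#### 6.2.1 Proof of Proposition 1

Let $\varphi\in\{\sigma',\sigma''\}$. The function $F=J_2\theta$, respectively $F=\tilde J_2\theta$, equals $\langle V(x),\theta\rangle$, where

$$
V(x)_j=a_j\big(\varphi^\circ(\langle w_j,x\rangle)\,x-\mathbb E\varphi'(\mathsf g)\,w_j\big).
$$

It has mean zero, and

$$
\nabla F(x)=\operatorname{av}_ja_j\varphi^\circ(\langle w_j,x\rangle)\theta_j+\operatorname{av}_ja_j\varphi'(\langle w_j,x\rangle)\langle\theta_j,x\rangle w_j .
$$

Both terms are $O(\eta\|\theta\|)$ in $L_2$. For the first, apply (9) to each coordinate. For the second, use (E1). The Gaussian Poincaré inequality gives $\|F\|_{L_2}\lesssim\eta\|\theta\|$.

Let $\mathbb G_{ik}=\langle V(X_i),V(X_k)\rangle$, so that $J_2J_2^*$, respectively $\tilde J_2\tilde J_2^*$, equals $\mathbb G/N$. Up to terms whose moments are all bounded,

$$
\mathbb G_{ik}=\langle X_i,X_k\rangle\operatorname{av}_ja_j^2\varphi^\circ(\langle w_j,X_i\rangle)\varphi^\circ(\langle w_j,X_k\rangle).
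$$

Apply (9) to $(\varphi^\circ)^2$ when $i=k$, and conditionally on $X_i$ when $i\ne k$. For each fixed $n\ge1$, this gives

$$
\|\mathbb G_{ii}-d\,\bar a\operatorname{Var}\varphi(\mathsf g)\|_{L_n}\le C_nd\eta,\qquad \|\mathbb G_{ik}\|_{L_n}\le C_n\sqrt d\,\eta\quad(i\ne k).
$$

Let $\mathbb G^\circ$ be the off-diagonal part of $\mathbb G$. Decoupling with random selectors, as in [4] and [22, Chapter 6], gives

$$
\mathbb E|\mathbb G^\circ|\le4\max_{I\subset[N]}\mathbb E|\mathbb G_{I\times I^c}| .
$$

Given $(X_k)_{k\notin I}$, the rows $y_i$ of $\mathbb G_{I\times I^c}$ are independent. By the $L_2$ bound just proved, $|\mathbb Ey_iy_i^\top|\lesssim\eta^2|\mathbb G_{I^c\times I^c}|$.

Rudelson's inequality [23, 24] states that independent random vectors $y_i$ in a space of dimension at most $N$ satisfy

$$
\mathbb E\Big|\sum_iy_iy_i^\top\Big|\le2\Big|\sum_i\mathbb Ey_iy_i^\top\Big|+C\log N\;\mathbb E\max_i|y_i|^2 .
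$$

We deduce that $(\mathbb E|\mathbb G^\circ|)^2\prec N\eta^2(d+\mathbb E|\mathbb G^\circ|)$. Since $N\eta^2=\delta^2d$, this gives $\mathbb E|\mathbb G^\circ|\prec\delta d$. The diagonal fluctuates by $O_\prec(d\eta)$, which is smaller. Markov's inequality completes the proof. ∎

#### 6.2.2 Proof of Proposition 2

By a union bound, with high probability $|\sum_{i\in I}X_iX_i^\top|\lesssim d+|I|\log N$ for all $I\subset[N]$. Integrating over the level sets of $|c|$ gives

$$
\Big|\frac1N\sum_i|c_i|X_iX_i^\top\Big|\prec\frac1N\sum_i|c_i|+\frac{\|c\|_\infty}\nu. \tag{22}
$$

Since $\sigma''$ is bounded, this implies (4).

For (5), put $c_i=\min(1,\operatorname{av}_j\langle\theta_j-\theta_j',X_i\rangle^2)$. The function $\sigma'$ is bounded and Lipschitz, so the Cauchy–Schwarz inequality gives, for $y\in\Theta$,

$$
\big((J_\theta-J_{\theta'})y\big)(X_i)^2\lesssim c_i\operatorname{av}_j\langle y_j,X_i\rangle^2 .
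$$

Average over $i$ and apply (22). By (E2), $N^{-1}\sum_ic_i\lesssim\|\theta-\theta'\|^2$, and (5) follows. ∎

#### 6.2.3 Proof of Lemma 1

Let $P$ be the orthogonal projection of $\mathbb R^m$ onto $a^\perp$, and let $B=P\operatorname{diag}(a)P$. Let $u_l$ be the $l$-th column of $U$. The $l$-th coordinate of $\omega$ satisfies

$$
\partial_\tau\omega^l=D_{ll}\,e^{\tau D_{ll}B}g_l,\qquad g_l=P\big(a\langle u_l,w\rangle\big)+\langle u_l,v_0\rangle\,a^2 .
$$

Since $|B|\le1$ and $\|\omega(0)\|\lesssim\eta$, we get $\|\omega\|+\|\partial_\tau\omega\|+|\mu|\lesssim R$. The equation for a single neuron then gives $\max_j|\omega_j|\prec(1+\tau)R$. Item 1 will follow once we know that $\tau\lesssim\log d$.

**A lower bound on the growth.** We claim that, with high probability,

$$
\|\partial_\tau\omega\|\ge c_\varepsilon\,\eta\,e^{(1-\varepsilon)\tau}\quad\text{for all }\tau\ge0. \tag{23}
$$

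Let $y=\sqrt d\,P(a\langle u_1,w\rangle)$, and let $\mathsf a\sim\mathrm{Unif}[-1,1]$. Let $B_\infty$ be the compression of multiplication by $\mathsf a$ to $\mathsf a^\perp\subset L_2[-1,1]$. Expand the projections $P$ and apply the law of large numbers. For each fixed $n$, we obtain the following limits in probability:

$$
\langle y,B^ny\rangle\to\mathbb E\mathsf a^{n+2},\qquad \langle y,B^na^2\rangle\to0,\qquad \langle a^2,B^na^2\rangle\to\langle\mathsf a^2,B_\infty^n\mathsf a^2\rangle .
$$

By polynomial approximation, these limits extend to continuous functions of $B$.

Both limiting spectral measures charge $(1-\varepsilon,1]$. For the first, which has density $x^2/2$, this is clear. For the second, note that $B_\infty^n\mathsf a^2$ is a polynomial of degree $n+2$. The closed span of these polynomials therefore has codimension at most two in $L_2[-1,1]$. It must contain a non-zero function $F$ supported in $(1-\varepsilon,1]$. Then $\langle F,B_\infty F\rangle>(1-\varepsilon)\|F\|^2$, which proves the assertion. The same argument applies near $-1$.

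Hence the spectral measure of $g_1$ under $D_{11}B$ gives mass at least $c_\varepsilon(d^{-1}+\langle u_1,v_0\rangle^2)$ to $[1-\varepsilon,1]$. The bracket is $\gtrsim\eta^2$. In case (A) this holds because $|\langle u_1,v_0\rangle|\gtrsim1/\alpha$. In case (B) it holds because $m\ge d$. This proves (23).

**Item 2.** A direct computation gives $\partial_\tau q=\alpha c_2\|\partial_\tau\omega\|^2/K\ge0$. Also $|q(0)|\lesssim\alpha\eta^2=o(1)$. Hence $E_\chi$ stays positive, and $\dot E_\chi\le-E_\chi/T$.

In particular $q\le\lambda$, so (23) gives $\alpha\eta^2e^{2(1-\varepsilon)\tau}\le C_\varepsilon$. Since $\alpha\eta^2\ge1/d$, we obtain $\tau\lesssim\log d$ and $R\prec\alpha^{-1/2}$.

As long as $q\le\lambda/2$, we have $\dot\tau\gtrsim1$. Thus $q\ge\lambda/2$ for $t\ge\log^2d$. Since $q\lesssim\alpha R^2$, this gives $R\gtrsim\alpha^{-1/2}$.

**Item 3.** If $K=1$, then $Q=qD$. In case (B) we have $\sqrt{d/m}\lesssim T^{-4}$. Put $\bar\omega_j=e^{\tau a_jD}U^\top w_j$. Apply Bernstein's inequality conditionally on $a$, on a polynomially fine grid of values $\tau\lesssim\log d$. Using the mirror symmetry, we obtain

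$$
|\operatorname{av}_ja_j^2\bar\omega_j|\prec\frac{e^\tau}{\sqrt{md}},\qquad \operatorname{av}_ja_j\bar\omega_j\bar\omega_j^\top=\frac{\operatorname{av}_ja_je^{2\tau a_j}}d\,D+O_\prec\Big(\frac{R^2}{\sqrt m}\Big).
$$

The difference $\omega-\bar\omega$ has initial norm $O(1/\alpha)$ and satisfies

$$
\|\partial_\tau(\omega-\bar\omega)\|\le\|\omega-\bar\omega\|+C\,|\operatorname{av}_ja_j^2\bar\omega_j| .
$$

Therefore $\|\omega-\bar\omega\|\prec e^\tau/\alpha\le R\sqrt{d/m}$. So $Q$ is within $O_\prec(\alpha R^2T^{-4})$ of a multiple of $D$, and hence of $qD$. ∎

#### 6.2.4 Proof of Lemma 2

It remains to verify (E3)–(E6). We also condition on the conclusions of Lemma 1, which involve only the initialization.

**(E3).** For a fixed unit vector $v$, the variable $\langle G_j^\psi,v\rangle$ is an average of $N$ independent centered variables with bounded moments of all orders. By Rosenthal's inequality, its $L_n$ norm is at most $C_nN^{-1/2}$. Summing over coordinates and taking $n$ large gives the bounds on $U^\top G_j^\psi$ and $G_j^\psi$. The same argument bounds $J_1^*\psi$, since $\mathbb E\psi=0$ and $\mathbb E\psi X=0$.

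In $\langle G_j^\psi,X_i\rangle$, the $i$-th summand contributes $O_\prec(d/N)$. The sum of the other terms is independent of $X_i$ and has norm $O_\prec(\nu^{-1/2})$. This gives the stated bound.

Finally, for fixed $y\in\Theta$, (10) gives $\mathbb E\langle G^\psi,y\rangle^2\prec\eta^2\|y\|^2/N$. Sum this over $y=aw$ and $y=av$, with $v$ running through an orthonormal basis of $\mathbb R^d$. Markov's inequality then gives the bound on $J_1G^\psi$.

**(E4).** Truncate $\psi$ at level $\log^2d$. Apply Bernstein's inequality on a $d^{-10}$-net of points $v$ and a $1/4$-net of directions. This gives

$$
\sup_{|v|\le2}|\nabla^2H_\psi(v)-\mathbb E\nabla^2H_\psi(v)|\prec\nu^{-1/2}.
$$

For $\psi=\xi$ the expectation is zero. For a unit vector $u\perp v$, independence gives

$$
\mathbb E\big[(\langle u,X\rangle^2-1)\,\sigma''(\langle v,X\rangle)XX^\top\big]=2\,\mathbb E\sigma''(|v|\mathsf g)\,uu^\top .
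$$

Both sides are $O(1)$-Lipschitz functions of the unit vector $u$, in operator norm. Moreover, $\mathbb E\sigma''(|v|\mathsf g)=c_2+O(||v|-1|)$. Each column of $U$ is within distance $O(|U^\top v|)$ of a unit vector orthogonal to $v$. Summing over the columns proves (E4).

**(E5).** The left-hand side of (E5) is a seminorm $\mathcal M(\pi)$. By (9) and Proposition 1, $\mathbb E\mathcal M(\pi)\prec\eta\|\pi\|$ whenever $\pi$ does not depend on the data.

Put $\pi_\tau=\pi/R^n$. By Lemma 1, $\|\pi_0\|+\|\partial_\tau\pi_\tau\|\prec1$, and $\tau$ ranges over an interval of length $O(\log d)$. Now apply Markov's inequality to

$$
\sup_\tau\mathcal M(\pi_\tau)\le\mathcal M(\pi_0)+\int\mathcal M(\partial_\tau\pi_\tau)\,d\tau .
$$

**(E6).** The curve $\theta^{(i)}$ is independent of $X_i$. Gaussian concentration gives (E6) for all $i$ on a grid of times with mesh $d^{-3}$. The leave-one-out loss is non-increasing, so $\|\dot\theta^{(i)}\|\prec\sqrt d$ by (E2). This extends the bound to all $t\le T_*$. ∎

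#### 6.2.5 Proof of Proposition 3

Project $V$ and $f^*$ onto the second Hermite chaos. This space consists of the functions $\langle x,Ax\rangle-\operatorname{Tr}A$ with $A$ symmetric, whose squared norm is $2\|A\|_{HS}^2$. The target projects to $A=\lambda UDU^\top$.

Let $B_1,\dots,B_n$, with $n\le N$, be a Hilbert–Schmidt orthonormal basis of the projection of $V$. For a uniform unit vector $u$ independent of $V$,

$$
\mathbb E\sum_i\langle uu^\top,B_i\rangle^2=\mathbb E\sum_i\frac{(\operatorname{Tr}B_i)^2+2}{d(d+2)}\le\frac{d+2N}{d^2}.
$$

By the triangle inequality, the projection of $UDU^\top$ onto the span of the $B_i$ has expected squared norm at most $3K^2N/d^2$. Since $\|UDU^\top\|_{HS}^2=K$, the claim follows. ∎
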